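# Two-dimensional gravity water waves with non-localized data exist for time $\varepsilon^{-10+\delta}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional gravity water waves in infinite depth, with data of size $\varepsilon$ in an unweighted Sobolev space on the line. For every $\delta>0$, sufficiently regular solutions exist for time $\varepsilon^{-10+\delta}$. The best previous lifespan was $\varepsilon^{-6}$. Our bound also exceeds the time $\varepsilon^{-8}$ conjectured by Ifrim and Tataru for general one-dimensional cubic flows.

## 1. Introduction

In the Zakharov formulation, the surface elevation $h$ and the trace $\psi$ of the velocity potential satisfy
$$h_t=G(h)\psi,\qquad \psi_t=-h-\tfrac12\psi_x^2+\frac{(G(h)\psi+h_x\psi_x)^2}{2(1+h_x^2)},\qquad x\in\mathbb R, \tag{1.1}$$
where $G(h)$ is the Dirichlet–Neumann operator. Put $\Lambda=|D|^{1/2}$ and $u=h+i\Lambda\psi$.

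Small *localized* data give global solutions [IP, AD2]. For data that are only of size $\varepsilon$ in a Sobolev space, the known lifespans are as follows.

| Lifespan | Source |
|---|---|
| $\varepsilon^{-2}$ | [W2, IP, AD1, HIT] |
| $\varepsilon^{-3}$ | Wu [W3]; Berti–Feola–Pusateri [BFP] on the circle |
| $\varepsilon^{-4}$ | Zheng [Z] |
| $\varepsilon^{-6}$ | Deng–Ionescu–Pusateri [DIP, Theorem 1.2] |

Ifrim and Tataru conjectured a lifespan $\varepsilon^{-8}$ for one-dimensional flows with conservative cubic nonlinearities, and proved it for Schrödinger-type equations [IT2, IT3]. Ifrim, Pineau and Tataru [IPT] identify this as the relevant conjecture for (1.1), and leave that problem to future work.

**Theorem 1.** *There is an absolute constant $C_*$ with the following property. Let $0<\delta\le1$ and let $k\ge C_*/\delta$ be an integer. There is $\varepsilon_0>0$ such that, if $\|u_0\|_{H^{5k}}\le\varepsilon\le\varepsilon_0$, then (1.1) has a unique solution*
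$$u\in C([0,T_\varepsilon];H^{5k-1}),\qquad T_\varepsilon=\varepsilon^{-10+\delta},$$
*with $u(0)=u_0$. For $0\le t\le T_\varepsilon$ it satisfies*
$$\big|\,\|u(t)\|_{H^{3k}}^2-\|u_0\|_{H^{3k}}^2\big|\le\varepsilon^{2+\delta/6}. \tag{1.2}$$

No weighted norm or additional low-frequency condition is assumed. Taking $\delta=1$ gives the lifespan $\varepsilon^{-9}$ in one fixed Sobolev space. We need more derivatives than [Z, DIP], and the $O(\varepsilon)$ bound is in a lower norm than that of the data. We do not treat periodic waves, and we do not claim that the exponent 10 is optimal.

**Method.** Up to frequencies that are a small power of $1/\varepsilon$, losses of derivatives are affordable. In that range we adapt the density–flux identities and translation-invariant interaction Morawetz estimates of Ifrim and Tataru [IT1, IT2]; see also [PV].

Sextic interactions of nearly equal frequencies would stop this argument at time $\varepsilon^{-8}$. We show that reversibility forces their symbol to vanish on the diagonal, which gains a further factor $\varepsilon^2$. The vanishing of the interaction coefficient at the Benjamin–Feir resonances, used in [BFP, DIP], is not needed.

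For higher frequencies we use that they travel slowly. We prove local energy decay along all slow curves (compare [AIT]). From it we build a weight, in the spirit of Alinhac's ghost weight [Al], which absorbs the quasilinear terms.

## 2. Standard tools and the bootstrap

Let $\mathcal H$ have symbol $-i\operatorname{sgn}\xi$, so that $|D|=\mathcal H\partial_x$. Define
$$B=\frac{G(h)\psi+h_x\psi_x}{1+h_x^2},\quad V=\psi_x-Bh_x,\quad a=1+B_t+VB_x,\quad \theta=a_t+Va_x-aV_x .$$
Let $(\Delta_j)_{j\ge0}$ be an inhomogeneous Littlewood–Paley decomposition, and put $T_fg=\sum_{j\ge10}\Delta_{\le j-10}f\,\Delta_jg$. We use the following known facts.

**(T1) Local theory** [W1, AD1, AD2]. There is an absolute $s_0$ such that, for $s\ge s_0+1$, small data $u_0\in H^s$ give a unique local solution in $C_tH^{s-1}$. It continues as long as $\|u\|_{H^{s_0}}$ stays below a constant $c_s>0$.

**(T2) The Dirichlet–Neumann operator.** Let $s\ge5$ and let $\|h\|_{H^s}$ be small. Then $\|G(h)\psi\|_{H^{s-1}}\lesssim\|\Lambda\psi\|_{H^{s-1/2}}$, and
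$$\big\|G(h)\psi-|D|(\psi-T_Bh)+\partial_xT_Vh\big\|_{H^{2s-5}}\lesssim\|u\|_{H^s}^2 .$$
See [AD1, Theorem 2.1.1], which builds on [AM]. The choice of paraproduct cutoff affects only the remainder. The shape derivative [L] is
$$d_hG(h)\psi\cdot\dot h=-G(h)(B\dot h)-\partial_x(V\dot h). \tag{2.1}$$

**(T3) Paraproducts** [M]. The operator $T_f$ is bounded on every $H^s$, with norm $\lesssim\|f\|_\infty$. It commutes with $\mathcal H$, and $[\partial_x,T_f]=T_{f_x}$. For real $f,g\in W^{m,\infty}$, the operators $T_fT_g-T_{fg}$ and $T_f^*-T_f$ gain $m-1$ derivatives on every $H^s$. For $s\ge1$, the map $(f,g)\mapsto fg-T_fg-T_gf$ is bounded from $H^s\times H^s$ to $H^{2s-1}$.

**Constants.** Set
$$K=\varepsilon^{-100/k},\qquad \mu=\varepsilon^{30}.$$
Constants in $\lesssim$ may depend on $k$ and $\delta$. A constant $C$ in an exponent or a Sobolev index is always absolute. We write $X\lessapprox Y$ for $X\lesssim K^CY$. In particular, fixed powers of $\log(1/\varepsilon)$ are $\lessapprox1$.

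Only finitely many exponents $C$ occur. We can therefore choose $C_*$ large, and then $\varepsilon_0$ small, so that each bound $X\lessapprox Y$ below implies $X\le\varepsilon^{-\delta/100}Y$.

**Bootstrap.** Assume that on $[0,T]$, with $T\le T_\varepsilon$,
$$\|u\|_{H^{3k}}\le2\varepsilon,\qquad \|u\|_{H^{4k}}\le K^k\varepsilon. \tag{2.2}$$
Interpolation gives $\|u\|_{H^{3k+C}}\lessapprox\varepsilon$. We shall prove (1.2) and
$$\|u\|_{H^{4k}}\le\tfrac12K^k\varepsilon \tag{2.3}$$
on $[0,T]$. By (T1) and continuity, this proves Theorem 1.

## 3. A cubic equation with bounded spectrum

Write $\omega(\xi)=|\xi|^{1/2}$, $z^+=z$ and $z^-=\bar z$. For $\sigma\in\{\pm\}^n$, define the form with symbol $c$ by
$$c[v_1^{\sigma_1},\dots,v_n^{\sigma_n}](x)=(2\pi)^{-n}\int c(\xi)\prod_j\big(\hat v_j(\xi_j)e^{ix\xi_j}\big)^{\sigma_j}\,d\xi .$$
For $A\subset\{1,\dots,n\}$, put
$$\xi_A=\sum_{j\in A}\sigma_j\xi_j,\qquad \Sigma=\sum_j\sigma_j\xi_j,\qquad \Omega=\sum_j\sigma_j\omega(\xi_j).$$
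Applying $\partial_x$ multiplies the symbol by $i\Sigma$. Differentiating along the flow $v_t=-i\Lambda v$ multiplies it by $-i\Omega$.

Let $d(\xi)=(\xi^2+\mu^2)^{1/2}$. A *tree symbol* is a product of at most $C$ factors of the types $\operatorname{sgn}\xi_j$, $|\xi_j|^{1/2}$, $\xi_A$ and $d(\xi_A)$.

We use the quadratic part of the normal form of [CHSW, CS]. With $\beta=\mathcal Hh$, set
$$\tilde h=h+\tfrac12|D|(\beta^2),\qquad \tilde\psi=\psi+\mathcal H(\beta|D|\psi),\qquad \tilde u=\tilde h+i\Lambda\tilde\psi,$$
and let $v=\mathbf 1_{\{\mu\le|D|\le K^2\}}\tilde u$.

**Lemma 2.** *The following hold on $[0,T]$.*

*(a) We have $\|v\|_{H^{3k}}\lesssim\varepsilon$ and*
$$(\partial_t+i\Lambda)v=\mathcal N(v)+\Gamma,\qquad\|\Gamma\|_{H^{3k}}\lessapprox\varepsilon^{12}. \tag{3.1}$$
*Here $\mathcal N$ is a fixed real linear combination of forms in $v,\bar v$ of degrees $3,\dots,11$. Each symbol is $i\,o(\Sigma)$ times a tree symbol, where $o(\xi)$ is one of $|\xi|^{1/2}$, $|\xi|^{1/2}\operatorname{sgn}\xi$, $|\xi|$, $\xi$.*

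*(b) The quantity $\|u\|_{H^{3k}}^2-\|v\|_{H^{3k}}^2$ differs from its initial value by $\lessapprox\varepsilon^3$.*

*(c) Up to an error $\lessapprox\varepsilon^{12}$ in $H^3$, $\theta$ is a fixed linear combination of forms in $v,\bar v$ of degrees $2,\dots,11$ with tree symbols.*

*Proof.* **Expansion.** Call a *tree* any expression built from the four fields $h,\mathcal Hh,\psi_x,|D|\psi$ using products, $\partial_x$ and $|D|$.

Iterating (2.1) and using (T2) shows that $u\mapsto G(h)\psi$ has bounded derivatives of any fixed order near zero, with a fixed loss of Sobolev regularity. It also shows that each nonlinear Taylor term is a sum of terms $\partial_x(\text{tree})$ and $|D|(\text{tree})$.

Since $\mathcal H\partial_x=|D|$ and $\mathcal H|D|=-\partial_x$, the time derivatives of all four fields have Taylor expansions in trees. So do $B,V,a$ and $\theta$. We stop all expansions at degree 11. The remainders are bounded in $H^{3k}$ by a constant times $\|u\|_{H^{3k+C}}^{12}\lessapprox\varepsilon^{12}$.

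The linear part of $a-1$ is $-|D|h$. Thus $a_t$ and $V_x$ both have linear part $\psi_{xx}$, and $\theta$ has no linear part.

**Cancellation of quadratic terms.** We have
$$(\partial_t+i\Lambda)\tilde u=(\tilde h_t-|D|\tilde\psi)+i\Lambda(\tilde\psi_t+\tilde h). \tag{3.2}$$
With $U=\psi_x$, the quadratic parts of the two brackets are
$$\partial_x\big(\mathcal Hh\,\mathcal HU-hU-\mathcal H(h\mathcal HU+U\mathcal Hh)\big),\qquad \tfrac12\big((\mathcal HU)^2-U^2\big)-\mathcal H(U\mathcal HU).$$
Both vanish by Cotlar's identity $\mathcal Hf\,\mathcal Hg=fg+\mathcal H(f\mathcal Hg+g\mathcal Hf)$. Each remaining Taylor term of (3.2) is a constant times $\partial_x$, $|D|$, $\Lambda$ or $\Lambda\mathcal H$ applied to a tree.

The four fields of $\tilde u$ differ from those of $u$ by quadratic trees. Repeated substitution therefore rewrites all our expansions in the fields of $\tilde u$, with remainders of the same size. Call the resulting polynomial in (3.2) $\mathcal N^0(\tilde u)$.

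**Reality.** All these formulas respect reflection and time reversal. Each term therefore contains an even total number of operators $\partial_x$ and $\mathcal H$. The first bracket of (3.2) is odd in $\tilde\psi$, and the second is even. Each $\partial_x$, each $\mathcal H$ and each $\Lambda\tilde\psi=(\tilde u-\bar{\tilde u})/2i$ contributes one imaginary factor. Hence all symbols of $\mathcal N^0$ are purely imaginary.

**Truncation.** The symbols are $O(\prod\langle\xi_j\rangle^C)$, so we can estimate the forms by Young's inequality in frequency.

The part of $\mathcal N^0(\tilde u)$ with $|\xi|<\mu$ has norm $\lessapprox\mu^{1/2}$, because of the factor $o(\Sigma)$. Also $\|\mathcal N^0(\tilde u)\|_{H^{4k-C}}\lesssim K^k\varepsilon$. Its part with $|\xi|>K^2$ therefore has $H^{3k}$ norm $\lessapprox K^{-k}=\varepsilon^{100}$. Similarly, (2.2) and Cauchy–Schwarz give
$$\|\langle\xi\rangle^{3k+C}\,\widehat{(\tilde u-v)}\|_{L^1}\lessapprox\varepsilon^{15}.$$
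We may thus replace $\tilde u$ by $v$ in every form of degree at least two. Finally we replace each factor $|\xi_A|$ by $d(\xi_A)$, at a cost $\lessapprox\mu$. This proves (a) and (c).

For (b), note that $\|u-\tilde u\|_{H^{3k}}\lessapprox\varepsilon^2$. The part of $\tilde u$ above frequency $K^2$ has $H^{3k}$ norm $\lessapprox\varepsilon^{100}$. By (3.2), the norm of the part below frequency $\mu$ changes by $\lessapprox T\varepsilon^{12}\le\varepsilon^2$. ∎

## 4. Frequency pieces and space-time norms

Fix an integer $i_*$ with $2^{1-i_*}\le\delta/16$. Put $n_*=3+2i_*$ and $\tau=10^{-3}/n_*$, so that $\tau<10^{-4}$. Choose $0\le\chi\in C_c^\infty(-1,1)$ with $\sum_j\chi(\cdot-j)=1$. For an index $I=(\iota,j)\in\{\pm\}\times\mathbb Z$, set
$$\chi_I(\xi)=\mathbf 1_{\iota\xi>0}\,\chi(\tau^{-1}\log|\xi|-j),\quad v_I=\chi_I(D)v,\quad\lambda_I=e^{\tau j},\quad m_I=\varepsilon\langle\lambda_I\rangle^{-3k}.$$
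Only indices with $\mu\lesssim\lambda_I\lesssim K^2$ contribute to $v$, and there are $\lessapprox1$ of them. We have $\|v_I\|_{L^2_x}\lesssim m_I$ and $\|v_I\|_{L^\infty_x}\lessapprox m_I$.

The distance between $(\iota,j)$ and $(\iota',j')$ is $|j-j'|$ if $\iota=\iota'$, and $\infty$ otherwise. A pair of indices is *transversal* if its distance is at least $n_*$. Frequencies from a non-transversal pair have the same sign and ratio at most $1.002$.

### Symbol classes

If $c(\xi)=\int e^{iy\cdot\xi}d\nu(y)$, put
$$\|c\|_{\mathcal A}=\int d|\nu|,\qquad\|c\|_{\mathcal A_\lambda}=\int(1+\lambda|y|)\,d|\nu|.$$
Both are algebra norms, and both are stable under fixed linear substitutions.

A function is *smooth at scale $\lambda$* if $|\partial^\alpha c|\lesssim_\alpha\lambda^{-|\alpha|}$. After a smooth cutoff to $|\xi|\lesssim\lambda$, such a function has $\mathcal A_\lambda$ norm $\lesssim1$.

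A *monomial of size $M$* is a form $c[v_{I_1}^{\sigma_1},\dots,v_{I_n}^{\sigma_n}]$ with $\|c\|_{\mathcal A}\le M$. It is an integral of products of translates of its factors, against a measure of mass at most $M$. Hölder's inequality therefore applies to it.

We need two facts.

**(S1)** If $\varphi\in C_c^\infty$ and $\mu\lesssim\lambda\lesssim K^2$, then $\|d\,\varphi(\cdot/\lambda)\|_{\mathcal A_\lambda}\lessapprox\lambda$.

To see this, rescale to $\lambda=1$, which replaces $\mu$ by $\mu'=\mu/\lambda$. The function and its second derivative are bounded in $L^1$, and its third derivative has $L^1$ norm $O(1/\mu')$. Its kernel is thus $O(\langle y\rangle^{-2}\langle\mu'y\rangle^{-1})$, whose first moment is at most logarithmic in $1/\mu'$.

It follows that a tree symbol localized to any pieces of $v$ has $\mathcal A$ norm $\lessapprox1$. If all $|\xi_j|\sim\lambda$, it has $\mathcal A_\lambda$ norm $\lessapprox1$. A factor $o(\Sigma)$ localized to $|\Sigma|\sim\lambda$ contributes $\lessapprox\lambda^{1/2}$ to either norm.

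**(S2)** Suppose $c$ vanishes on the common kernel of fixed independent linear forms $L_i$. Then $c=\sum_i\lambda^{-1}L_ic_i$, with $\|c_i\|_{\mathcal A}\lesssim\|c\|_{\mathcal A_\lambda}$.

This is the first-order Taylor formula in the variables $L_i$, combined with $\|\nabla c\|_{\mathcal A}\lesssim\lambda^{-1}\|c\|_{\mathcal A_\lambda}$.

### The bilinear bounds

Space-time norms are taken over $[0,T]\times\mathbb R$. Write $v^y=v(t,x+y)$ and define
$$W_n=\sup_{\operatorname{dist}(I,J)\ge n}\ \sup_y\frac{\|v_Iv_J^y\|_{L^2_{t,x}}}{m_Im_J},\qquad Z=\sup_{\operatorname{dist}(I,J)<n_*}\ \sup_y\frac{\|\partial_x(v_I\bar v_J^y)\|_{L^2_{t,x}}}{\lambda_Im_Im_J}.$$

**Proposition 3.** *Under (2.2),*
$$W_{n_*}\le\varepsilon^{-\delta/8},\qquad Z\le\varepsilon^{-2+\delta/4}. \tag{4.1}$$

These quantities are continuous in $T$ and vanish at $T=0$. We may therefore assume (4.1) and improve it, which we do in Sections 5 and 6.

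Apply $\|F\|_\infty\lesssim\|F_x\|_2^{2/3}\|F\|_1^{1/3}$ to $F=|v_I|^2$ and integrate in time. This gives
$$\|v_I\|_{L^6_{t,x}}^6\lessapprox T^{1/3}Z^{4/3}m_I^6,\qquad \|v_I\|_{L^8_{t,x}}^8\lessapprox Z^2m_I^8.$$
Hence (4.1) implies
$$\|v_I\|_{L^6_{t,x}}^3\lessapprox\varepsilon^{-3+\delta/3}m_I^3,\qquad\|v_I\|_{L^8_{t,x}}^4\lessapprox\varepsilon^{-2+\delta/4}m_I^4. \tag{4.2}$$

## 5. Approximate local conservation laws

Write $\omega[\xi,\xi']=(\omega(\xi)-\omega(\xi'))/(\xi-\xi')$.

**Lemma 4.** *Assume (4.1). Fix $I$, let $\lambda=\lambda_I$, and let $\zeta(\xi,\xi')$ be smooth at scale $\lambda$. Put*
$$e=\zeta[v_I,\bar v_I],\qquad f=\big(\zeta\,\omega[\cdot,\cdot]\big)[v_I,\bar v_I].$$
*Then*
$$\partial_t(e+e_4)+\partial_x(f+f_4)=R,\qquad\|R\|_{L^1_{t,x}}\lessapprox\varepsilon^{\delta/5}m_I^2. \tag{5.1}$$
*Here $e_4$ and $\lambda^{1/2}f_4$ are sums of $O(1)$ quartic monomials of size $\lessapprox1$. In each monomial, all frequencies are comparable to $\lambda$ in absolute value, and at least one index is within distance 2 of $I$. The constants are bounded linearly by finitely many seminorms of $\zeta$.*

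*Proof.* **Step 1: parity.** Write each homogeneous density as $\sum_\sigma c_\sigma[v^{\sigma_1},\dots,v^{\sigma_n}]$, with $c$ symmetric under permutations of the pairs $(\sigma_j,\xi_j)$. Call the density *even* if $c_{-\sigma}=c_\sigma$ on $\{\Sigma=0\}$, and *odd* if $c_{-\sigma}=-c_\sigma$ there.

The density $e$ is even. The symbols of $\mathcal N$ are purely imaginary, so those of $\overline{\mathcal N}$ are their negatives, with all signs $\sigma_j$ reversed. Consequently, differentiating an even density along $v_t=\mathcal N(v)$ produces odd densities.

By (3.1), $\partial_te+\partial_xf$ consists of terms containing $\Gamma$ and of odd densities of degrees $4,\dots,12$. Their symbols are supported where
$$|\Sigma|\le3\tau\lambda\quad\text{and some }\xi_j\text{ lies in }I^*:=\{\xi:\iota\xi>0,\ |\log(|\xi|/\lambda)|\le3\tau/2\}. \tag{5.2}$$
In fact some $\xi_j$ lies in $\operatorname{supp}\chi_I$. Let $Q_\sigma$ be the quartic symbols.

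**Step 2: quartic geometry.** Call a quadruple of indices *bad* if it cannot be split into two transversal pairs. Put
$$\Psi(\xi)=\sum_{\text{bad}}\ \prod_{j=1}^4\chi_{I_j}(\xi_j).$$
Order a bad quadruple along the frequency axis and consider the pairing $(1,3),(2,4)$. One of these pairs is not transversal, so three of the indices are pairwise non-transversal.

Take a point of $\operatorname{supp}\Psi$ satisfying (5.2). Relabel so that the three close frequencies are $\xi_1,\xi_2,\xi_3$, and let $l=\sigma_1+\sigma_2+\sigma_3\in\{\pm1,\pm3\}$. Then (5.2) gives
$$|\sigma_4\xi_4+l\xi_1|\le0.01|\xi_1|.$$
In particular, all $|\xi_j|$ lie in $[\lambda/4,4\lambda]$. There are two cases.

- If $\sum\sigma_j\ne0$, then $\big|l+\sigma_4|l|^{1/2}\big|\ge3-\sqrt3$. Hence $|\Omega|\gtrsim\lambda^{1/2}$.
- If $\sum\sigma_j=0$, then $l=-\sigma_4$. All four frequencies are within 2% of $\iota\lambda$.

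**Step 3: division by the phase.** In the first case, set $b_\sigma=\Psi Q_\sigma/(i\Omega)$. By (S1), $\|b_\sigma\|_{\mathcal A_\lambda}\lessapprox1$.

In the second case it suffices, by permutation, to treat $\sigma=(+,-,+,-)$. On $\{\Sigma=0\}$, with all $\xi_j$ within 10% of $\iota\lambda$, use the coordinates
$$\tfrac14\sum\xi_j,\qquad p=\xi_1-\xi_2,\qquad q=\xi_3-\xi_2.$$
Then
$$\Omega=-pq\,\kappa,\qquad\kappa=\int_0^1\!\!\int_0^1\omega''(\xi_2+sp+s'q)\,ds\,ds',\qquad|\kappa|\sim\lambda^{-3/2}. \tag{5.3}$$
Each $\xi_A$ occurring in $Q_\sigma$ either has size comparable to $\lambda$ or equals $\pm p$ or $\pm q$. Since $d^2$ is a polynomial,
$$Q_\sigma=\lambda^{1/2}\sum_{\alpha,\alpha'\in\{0,1\}}\Big(\frac{d(p)}\lambda\Big)^{\alpha}\Big(\frac{d(q)}\lambda\Big)^{\alpha'}Q_{\alpha\alpha'},$$
where the $Q_{\alpha\alpha'}$ are smooth at scale $\lambda$, with bounds $\lessapprox1$.

The permutations $(12)(34)$ and $(14)(23)$ both reverse $\sigma$. They act on the coordinates by $p\mapsto-p$ and $q\mapsto-q$, respectively. By Step 1, $Q_\sigma$ is therefore odd in $p$ and odd in $q$. Since $d$ is even, we may replace each $Q_{\alpha\alpha'}$ by its part that is odd in both variables. That part is smoothly divisible by $pq/\lambda^2$.

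By (5.3) and (S1), $b^0=Q_\sigma/(i\Omega)$ has localized $\mathcal A_\lambda$ norm $\lessapprox1$. Extend it off the hyperplane by
$$b_\sigma(\xi)=\Psi(\xi)\,b^0(\xi_1,\xi_2,\xi_3,\xi_4+\Sigma)\,\varphi\big(\Sigma/(\tau\lambda)\big),$$
where $\varphi\in C_c^\infty(-\frac1{10},\frac1{10})$ and $\varphi(0)=1$. This symbol is supported in the set (5.2). By Step 2 its support lies well inside the coordinate region, so we may extend it by zero.

Define $e_4=\sum_\sigma b_\sigma[v^{\sigma_1},\dots,v^{\sigma_4}]$. This density is even, because $Q_\sigma$ and $\Omega$ both change sign with $\sigma$.

The symbol $i\Omega b_\sigma-\Psi Q_\sigma$ vanishes on $\{\Sigma=0\}$ and has $\mathcal A_\lambda$ norm $\lessapprox\lambda^{1/2}$. Let $f_4$ have the symbols
$$\frac{i\Omega b_\sigma-\Psi Q_\sigma}{i\Sigma}.$$
By (S2), their $\mathcal A$ norms are $\lessapprox\lambda^{-1/2}$. The stated support properties of $e_4$ and $f_4$ follow from (5.2) and Step 2.

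**Step 4: the remainder.** With these choices, $R$ consists of:

- terms containing $\Gamma$;
- the quartic density with symbols $(1-\Psi)Q_\sigma$;
- odd densities of degrees $5,\dots,14$, obtained by inserting $\mathcal N$ into $e$ or $e_4$.

The terms with $\Gamma$ have $L^1_{t,x}$ norm $\lessapprox T\varepsilon^{11}m_I^2\le\varepsilon m_I^2$.

By (S1), the other terms expand into $\lessapprox1$ monomials of size $\lessapprox1$. In each of them $|\Sigma|\le3\tau\lambda$, and at least two frequencies are $\gtrsim\lambda$ in absolute value. Thus, in degree $n$,
$$\prod_jm_{I_j}\lesssim\varepsilon^{n-2}m_I^2.$$
We apply (4.1) and (4.2) as in the table, placing any extra factors in $L^\infty$.

| Monomial | Hölder spaces | $L^1_{t,x}$ norm divided by $m_I^2$ |
|---|---|---|
| degree 4 (two transversal pairs) | $L^2\cdot L^2$ | $\lessapprox\varepsilon^{2-\delta/4}$ |
| degree 5 or 6, with a transversal pair | $L^2\cdot(L^6)^3$ | $\lessapprox\varepsilon^3\varepsilon^{-\delta/8}\varepsilon^{-3+\delta/3}=\varepsilon^{5\delta/24}$ |
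| degree at least 7 | $(L^6)^3\cdot(L^8)^4$ | $\lessapprox\varepsilon^5\varepsilon^{-3+\delta/3}\varepsilon^{-2+\delta/4}=\varepsilon^{7\delta/12}$ |

**Step 5: the sextic cancellation.** There remain the monomials of degree 5 or 6 with no transversal pair. Their frequencies have the same sign and ratios at most $1.002$, and one has absolute value at least $\lambda/4$. The bound $|\Sigma|\le3\tau\lambda$ then forces $\sum\sigma_j=0$. So the degree is 6, and we may take $\sigma=(+,-,+,-,+,-)$.

Let $c_\sigma$ be the full symmetrized sextic symbol of $R$. Since $-\sigma$ is a permutation of $\sigma$, symmetry and oddness give
$$c_\sigma(\xi,\dots,\xi)=c_{-\sigma}(\xi,\dots,\xi)=-c_\sigma(\xi,\dots,\xi).$$
Thus $c_\sigma$ vanishes on the diagonal.

Multiply $c_\sigma$ by a smooth cutoff equal to one on the pieces in question. The result has $\mathcal A_\lambda$ norm $\lessapprox1$, by (S1) and the bounds on $b_\sigma$. By (S2) it equals
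$$\sum_{j=1}^5\lambda^{-1}(\xi_j-\xi_{j+1})\,c_j,\qquad\|c_j\|_{\mathcal A}\lessapprox1.$$
The factor $\xi_j-\xi_{j+1}$ differentiates the product of two factors with opposite signs $\sigma_j$. Estimate that derivative in $L^2$ using $Z$, and the other four factors in $L^8$. The resulting bound is
$$\lessapprox\varepsilon^4\,Z\,\varepsilon^{-2+\delta/4}m_I^2\le\varepsilon^{\delta/2}m_I^2.$$
This proves (5.1). The whole construction is linear in $\zeta$. ∎

## 6. Interaction Morawetz estimates

*Proof of Proposition 3.* Let $E=e+e_4$, $F=f+f_4$ and $R$ be given by Lemma 4 for $I$. Let $E',F',R'$ be the corresponding quantities for $J$, translated by $y$. Then
$$\frac d{dt}\iint_{x<x'}E(x)E'(x')=\int(EF'-FE')\,dx+\iint_{x<x'}\big(R(x)E'(x')+E(x)R'(x')\big). \tag{6.1}$$

Let $\lambda_-=\min(\lambda_I,\lambda_J)$. Integrate (6.1) in time and multiply by $\lambda_-^{1/2}$. This factor compensates the sizes $\lambda_I^{-1/2}$ and $\lambda_J^{-1/2}$ of the fluxes.

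We have $\|E\|_{L^\infty_tL^1_x}\lessapprox m_I^2$, and likewise for $E'$. The boundary terms and the terms with $R,R'$ are therefore $\lessapprox m_I^2m_J^2$. The octic terms in $EF'-FE'$ obey the same bound, by (4.2).

The sextic terms are monomials of size $\lessapprox1$. Each has two factors with index $J$ and four factors as in Lemma 4 for $I$, or the reverse. Let $S_{IJ}$ be the supremum of the $L^1_{t,x}$ norms of such monomials of size one. We obtain
$$\lambda_-^{1/2}\Big|\iint\Big(M\cdot\big(\omega[\xi_1,\xi_2]-\omega[\xi_3,\xi_4]\big)\Big)[v_I,\bar v_I,v_J^y,\bar v_J^y]\,dx\,dt\Big|\lessapprox m_I^2m_J^2+S_{IJ} \tag{6.2}$$
for $M=\zeta(\xi_1,\xi_2)\zeta'(\xi_3,\xi_4)$. By a rapidly convergent Fourier series expansion, (6.2) holds for every $M$ that is smooth at scale $\lambda_I$ in $(\xi_1,\xi_2)$ and at scale $\lambda_J$ in $(\xi_3,\xi_4)$, near the relevant supports.

**Nearby pieces.** Suppose $\operatorname{dist}(I,J)<n_*$. The integral in (6.2) depends only on the symbol on $\{\Sigma=0\}$. There, in the notation of (5.3),
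$$\omega[\xi_1,\xi_2]-\omega[\xi_3,\xi_4]=-q\kappa,$$
while $|\partial_x(v_I\bar v_J^y)|^2$ has symbol $q^2$. Choose $M=-q/(\lambda_-^{1/2}\lambda_I^2\kappa)$, which is smooth at scale $\lambda_I$. Estimating $S_{IJ}$ by six $L^6$ norms gives
$$Z^2\lessapprox1+\varepsilon^2\varepsilon^{-6+2\delta/3}.$$
Thus $Z\lessapprox\varepsilon^{-2+\delta/3}$, which improves the second bound in (4.1).

**Separated pieces.** Suppose $\operatorname{dist}(I,J)\ge n+2$, with $n\ge3$. Since $\omega'(\xi)=\operatorname{sgn}\xi/(2|\xi|^{1/2})$,
$$|\omega[\xi_1,\xi_2]-\omega[\xi_3,\xi_4]|\sim\lambda_-^{-1/2}.$$
We may therefore take $M=\lambda_-^{-1/2}(\omega[\xi_1,\xi_2]-\omega[\xi_3,\xi_4])^{-1}$. The left side of (6.2) is then $\|v_Iv_J^y\|_{L^2_{t,x}}^2$.

Each sextic monomial contains a pair of indices at distance at least $n$. Put that pair in $L^2$ and the other four factors in $L^8$. This gives $W_{n+2}^2\lessapprox1+\varepsilon^{\delta/4}W_n$, and hence
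$$W_{n+2}^2\le\varepsilon^{-\delta/100}+W_n. \tag{6.3}$$

If $3\le\operatorname{dist}(I,J)<n_*$, the product $v_I\bar v_J^y$ has spectrum in $|\xi|\gtrsim\lambda_I$. So $W_3\lesssim Z+W_{n_*}$, and (4.1) gives $W_3\le\varepsilon^{-2}$. Induction using (6.3) yields
$$W_{3+2i}\le2\max\big(\varepsilon^{-\delta/100},\varepsilon^{-2^{1-i}}\big).$$
At $i=i_*$ we get $W_{n_*}\le2\varepsilon^{-\delta/16}$, which improves the first bound in (4.1). ∎

*Proof of (1.2).* For each $I$, apply Lemma 4 with a symbol satisfying
$$\zeta(\xi,\xi)=\frac{\langle\xi\rangle^{6k}}{\langle\lambda_I\rangle^{6k}\sum_J\chi_J(\xi)^2}\quad\text{on }\operatorname{supp}\chi_I.$$
Integrate (5.1), multiply by $\langle\lambda_I\rangle^{6k}$, and sum over $I$. Since $\|e_4\|_{L^1_x}\lessapprox\varepsilon^2m_I^2$, we find
$$\big|\|v(t)\|_{H^{3k}}^2-\|v(0)\|_{H^{3k}}^2\big|\lessapprox\varepsilon^{2+\delta/5}.$$
Together with Lemma 2(b), this gives (1.2). ∎

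It remains to prove (2.3).

## 7. Decay along slow curves

Call a Lipschitz curve $\gamma:[0,T]\to\mathbb R$ *slow* if $|\dot\gamma|\le K^{-1/3}$. Translates of slow curves are slow.

**Lemma 5.** *For every slow curve $\gamma$ and $j=0,1,2$,*
$$\int_0^T|\partial_x^j\theta(t,\gamma(t))|\,dt\lessapprox\varepsilon^2.$$

*Proof.* Let
$$S=\sup_I\ \sup_{\gamma\text{ slow}}\int_0^T|v_I(t,\gamma(t))|^2dt,$$
which is finite. If $\lambda_I>K^{1/2}$, then $m_I\le\varepsilon^{151}$ and the integral is at most $\varepsilon^2$.

If $\lambda=\lambda_I\le K^{1/2}$, use Lemma 4 with $\zeta=\lambda^{-1/2}/\omega[\xi,\xi']$, so that $\lambda^{1/2}f=|v_I|^2$. We have
$$\frac d{dt}\int_{\gamma(t)}^\infty E\,dx=(F-\dot\gamma E)(t,\gamma(t))+\int_{\gamma(t)}^\infty R\,dx .$$
Multiply by $\lambda^{1/2}\le K^{1/4}$ and integrate in time. The monomial $e$ has size $\lesssim1$, so the term $\dot\gamma e$ contributes $\lesssim K^{-1/12}S$. The quartic terms contribute $\lessapprox\varepsilon^2S$. The boundary terms and $R$ contribute $\lessapprox\varepsilon^2$. Taking the supremum and absorbing gives $S\lessapprox\varepsilon^2$.

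Now use Lemma 2(c) and (S1). In each monomial of $\partial_x^j\theta$, estimate two factors using $S$ and the rest in $L^\infty$. The error term contributes $\lessapprox T\varepsilon^{12}\le\varepsilon^2$. ∎

Call a positive function $\rho(x)$ an *admissible weight* if $|\partial_x^j\rho|\lesssim_j\rho$ for all $j$, and $\rho(x)\lesssim\langle x-x'\rangle^C\rho(x')$.

**Lemma 6.** *There is a function $g(t,x)$, Lipschitz in $t$, with $|\partial_x^j(g-1)|\lessapprox\varepsilon$ for each $j\ge0$. For almost every $t$ we have $g_t=-\rho^2$, where $\rho\le1$ is admissible with uniform constants, and*
$$|\theta|\lesssim\varepsilon\rho^2,\qquad|g_x|\le K^{1/3}\rho^2. \tag{7.1}$$

*Proof.* Let $\Theta=|\theta|+|\theta_x|$, and define
$$\Phi(t,x)=\sup\Big\{\int_0^t\Theta(t',\gamma(t'))\,dt':\ \gamma\text{ slow},\ \gamma(t)=x\Big\}.$$
Lemma 5 gives $0\le\Phi\lessapprox\varepsilon^2$. Translating the curves and using Lemma 5 with $j=1,2$ shows that $\Phi$ is Lipschitz in $x$, with constant $\lessapprox\varepsilon^2$. Since $\|\Theta\|_\infty\lessapprox\varepsilon^2$, it is also Lipschitz in $t$, with the same bound.

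A slow curve can be extended by a segment of slope $\pm K^{-1/3}$. Hence, almost everywhere,
$$\Phi_t\ge\Theta+K^{-1/3}|\Phi_x|.$$
Set
$$g=1-\varepsilon^{11}t-\varepsilon^{-1}\langle\cdot\rangle^{-2}*\Phi,\qquad\rho^2=\varepsilon^{11}+\varepsilon^{-1}\langle\cdot\rangle^{-2}*\Phi_t,$$
with convolution in $x$. The weight $\rho$ is admissible because $\Phi_t\ge0$ and $\langle x\rangle^{-2}$ is admissible. Finally, $|\theta|\lesssim\langle\cdot\rangle^{-2}*\Theta$ by the fundamental theorem of calculus. The stated bounds follow. ∎

## 8. The top-order energy estimate

### Paralinearization

Write $\equiv$ for equality up to an error of size $O(\varepsilon)$ in $H^{6k-C}$. All such errors are bounded using only $\|u\|_{H^{3k}}\le2\varepsilon$. Let
$$w=(1-\Delta_0)\psi-T_Bh,\qquad\mathcal L=\partial_t+T_V\partial_x.$$
By (T2), $h_t+\partial_xT_Vh\equiv|D|w$.

We recall the derivation of the second equation. System (1.1) can be written as
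$$h_t=B-Vh_x,\qquad \psi_t=-h-\tfrac12V^2-VBh_x+\tfrac12B^2.$$
Using (T3) and $\psi_x=V+Bh_x$, we get
$$w_t\equiv-h-T_VV-T_{Vh_x}B-T_{B_t}h,\qquad T_Vw_x\equiv T_VV+T_{Vh_x}B-T_{VB_x}h.$$
Thus $\mathcal Lw\equiv-T_ah$. With $\eta=T_ah$ and $\mathcal D=T_a\partial_x$, the system becomes
$$\mathcal L\eta\equiv\mathcal H\mathcal Dw+T_{\theta/a}\eta,\qquad\mathcal Lw\equiv-\eta. \tag{8.1}$$

The operator $\mathcal D$ commutes with $\mathcal H$. Moreover $[\mathcal L,\mathcal D]=T_\theta\partial_x$, up to an operator gaining $3k-C$ derivatives. So only the quadratic quantity $\theta$ appears when we commute with $\mathcal D$. Its Lagrangian counterpart plays a similar role in Wu's work [W1, W2].

Let $N=4k+1$, $\eta_N=\mathcal D^N\eta$ and $w_N=\mathcal D^Nw$. Up to errors $O(\varepsilon)$ in $H^{6k-N-C}$,
$$\mathcal L\eta_N=T_a|D|w_N+F_1,\qquad\mathcal Lw_N=-\eta_N+F_2, \tag{8.2}$$
where
$$F_1=\mathcal D^NT_{\theta/a}\eta+\mathcal C\eta,\qquad F_2=\mathcal Cw,\qquad\mathcal C=\sum_{j=0}^{N-1}\mathcal D^jT_\theta\partial_x\mathcal D^{N-1-j}.$$

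Both $\eta_N$ and $w_N$ are $O(\varepsilon)$ in $H^{-k-1}$. Since $k$ is large, pairing them, or their first derivatives, with the errors in (8.2) gives $O(\varepsilon^2)$. The same is true of any quadratic form in $\eta_N,w_N$ whose operator gains $3k-C$ derivatives.

### Weighted norms

For an admissible weight $\rho$, put $\|f\|_{s,\rho}=\|\rho f\|_{H^s}$. We use the standard equivalence [ET, §4.2]
$$\|f\|_{s,\rho}^2\sim\sum_j2^{2js}\|\rho\Delta_jf\|_2^2.$$
If $|c|\le\rho_1/\rho_2$ for admissible $\rho_1,\rho_2$, then $|\Delta_{\le j}c|\lesssim\rho_1/\rho_2$ for all $j\ge0$. It follows that
$$\|T_cf\|_{s,\rho_2}\lesssim\|c\rho_2/\rho_1\|_\infty\|f\|_{s,\rho_1}. \tag{8.3}$$
Derivatives have their usual mapping properties in these norms. So does $\mathcal H$ on functions with spectrum in $|\xi|\ge1$, such as $w_N$.

Take $g$ and $\rho$ from Lemma 6. Since $\|a-1\|_\infty\lesssim\varepsilon$, the operator $\mathcal D^N$ is an $O(\varepsilon)$ perturbation of $(T_1\partial_x)^N$ in these norms. Therefore
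$$\|f\|_{s+N,\rho}\lesssim\|\mathcal D^Nf\|_{s,\rho}+\|f\|_2, \tag{8.4}$$
and the same holds without the weight. Set
$$\mathcal P=\|\eta_N\|_{0,\rho}^2+\|w_N\|_{1/2,\rho}^2.$$
By (7.1), (8.3) and (8.4),
$$\|F_1\|_{0,1/\rho}+\|F_2\|_{1/2,1/\rho}\lesssim\varepsilon(\mathcal P^{1/2}+\varepsilon). \tag{8.5}$$

### The energy

Define
$$\mathcal E=\langle T_{g/a}\eta_N,\eta_N\rangle+\langle T_gw_N,|D|w_N\rangle.$$
Since $g$ and $a$ are close to 1, there is a constant $A$ such that
$$\mathcal E+A\varepsilon^2\sim\|h\|_{H^N}^2+\|w\|_{H^{N+1/2}}^2+\varepsilon^2\gtrsim\|u\|_{H^{4k}}^2. \tag{8.6}$$
The assumption on the data gives $\mathcal E(0)\lesssim\varepsilon^2$.

Differentiate $\mathcal E$ using (8.2), (T3) and the identities
$$(g/a)_t+(Vg/a)_x=\frac{g_t+Vg_x}a-\frac{g\theta}{a^2},\qquad|D|T_g=T_g|D|+T_{g_x}\mathcal H.$$
The two terms $\pm2\langle T_g|D|w_N,\eta_N\rangle$ cancel. The term $\langle T_{gV}\partial_xw_N,\mathcal H\partial_xw_N\rangle$ is $O(\varepsilon^2)$, because $\mathcal HT_{gV}$ is skew-adjoint up to a smoothing operator. What remains, for almost every $t$, is
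$$\begin{aligned}\mathcal E'={}&\langle T_{(g_t+Vg_x)/a-g\theta/a^2}\,\eta_N,\eta_N\rangle+\langle T_{g_t+Vg_x}w_N,|D|w_N\rangle-\langle\eta_N,T_{g_x}\mathcal Hw_N\rangle\\&+2\langle T_{g/a}F_1,\eta_N\rangle+\langle F_2,\,2T_g|D|w_N+T_{g_x}\mathcal Hw_N\rangle+O(\varepsilon^2).\end{aligned} \tag{8.7}$$

By (7.1), the coefficients of the first two terms are $-\rho^2+O(\varepsilon K^{1/3}\rho^2)$. To treat their main parts, we make three observations.

- The operator $T_{\rho^2}-\rho^2$ is smoothing of every order, since all derivatives of $\rho^2$ are bounded.
- On the spectrum of $w_N$, the operator $|D|-\langle D\rangle$ is a smooth multiplier of negative order.
- The operator $\rho\langle D\rangle\rho^{-1}-\langle D\rangle$ is bounded on $L^2$. Indeed, expand $\rho(x)/\rho(x')$ to first order in its kernel. This gives an order-zero multiplier composed with $\rho_x/\rho$, plus an operator with an integrable kernel.

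Together they give, for some $c>0$,
$$\langle T_{\rho^2}\eta_N,\eta_N\rangle+\langle T_{\rho^2}w_N,|D|w_N\rangle\ge c\mathcal P-O\big(\|w_N\|_{0,\rho}^2+\varepsilon^2\big).$$
We estimate all other terms of (8.7) by (7.1), (8.3) and (8.5). This yields
$$\mathcal E'+c\mathcal P\lesssim\varepsilon K^{1/3}\mathcal P+K^{1/3}\mathcal P^{1/2}\|w_N\|_{0,\rho}+\varepsilon^2. \tag{8.8}$$

Finally, split $w_N$ at frequency $K^{3/4}$. Since $\rho\le1$ and $\|w_N\|_{H^{-k-1}}\lesssim\varepsilon$,
$$\|w_N\|_{0,\rho}\lesssim K^{-3/8}\mathcal P^{1/2}+K^{3(k+1)/4}\varepsilon.$$
Because $3/8>1/3$, Young's inequality lets us absorb all terms containing $\mathcal P$ into the left side of (8.8). We obtain
$$\mathcal E'\lessapprox K^{3k/2}\varepsilon^2=\varepsilon^{-148}.$$
Integrate over a time at most $\varepsilon^{-10}$ and use (8.6). This gives $\|u\|_{H^{4k}}\lessapprox\varepsilon^{-79}$. Since $K^k\varepsilon=\varepsilon^{-99}$, the bound (2.3) follows, and Theorem 1 is proved. ∎
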